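\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}

\def \H{{\mathbb H}}
\def \R{{\mathbb R}}
\def \Q{{\mathbb Q}}
\def \Z{{\mathbb Z}}
\def \T{{\mathcal T}}

\begin{document}

\begin{center}
{\LARGE \bf On right-angled hyperbolic Coxeter polytopes\\[4pt]
of maximal dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{12pt}

\section*{Introduction}

Let $P$ be a convex polytope of finite volume in the hyperbolic space $\H^n$.
We say that $P$ is {\it right-angled} if each of its dihedral angles equals
$\pi/2$. In this case the images of $P$ under the group $\Gamma(P)$ generated
by the reflections in its facets form a {\it tiling} of $\H^n$.
Commensurability and arithmeticity of polytopes refer to the groups
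$\Gamma(P)$, considered up to conjugacy.

Right-angled polytopes in $\H^3$ are described by Andreev's
theorem~\cite{And}, and the compact ones already fall into infinitely many
commensurability classes (see~\cite{BD}). For $n\ge 4$ no description has been
available. As for Coxeter polytopes in general, the main known results are
bounds on the dimension, and most of them go back to Nikulin's
estimate~\cite{Nik} for the average complexity of a face. This approach gives
$n\le 81$ for all Coxeter polytopes of finite volume~\cite{GZ2}, $n\le 8$ for
simple ideal ones~\cite{FT}, $n\le 4$ for compact right-angled ones
(see~\cite{PV}), and $n\le 12$ for all right-angled ones~\cite{Duf}. The last
bound has recently been made sharp by a different method.

\begin{prop}[Kolpakov~\cite{Kol}]
A right-angled hyperbolic polytope of finite volume has dimension at most $8$.
\end{prop}

The two extreme dimensions, $4$ and $8$, are realized by the compact regular
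right-angled $120$-cell and by a polytope $P^8$ with $240$ facets found by
Potyagailo and Vinberg~\cite{PV}. Every right-angled polytope $D$ gives rise to
infinitely many others, since a convex union of finitely many tiles of its
tiling is again right-angled. We say that a polytope congruent to such a union
is {\it tiled by} $D$. It is natural to ask whether anything else exists in the
extreme dimensions. The closest earlier result is due to Guo and
Zheng~\cite{GZ1}. Answering a question from~\cite{PV}, they proved that the
$120$-cell has the smallest number of facets and the smallest volume among
compact right-angled $4$-polytopes.

We classify the polytopes in both extreme dimensions.

\begin{theorem}
\label{t4}
Every compact right-angled polytope in $\H^4$ is tiled by the right-angled
$120$-cell.
\end{theorem}

\begin{theorem}
\label{t8}
Every right-angled polytope of finite volume in $\H^8$ is tiled by $P^8$.
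\end{theorem}

Together with the classical results in dimensions $2$ and $3$,
Theorem~\ref{t4} completes the classification of compact right-angled
hyperbolic polytopes.

\begin{cor}
{\rm (a)} All compact right-angled $4$-polytopes are arithmetic and
commensurable. Each of them has at least $120$ facets, and its volume is an
integer multiple of the volume of the $120$-cell. The same holds for
right-angled $8$-polytopes, with $240$ and $P^8$ in place of $120$ and the
$120$-cell.

{\rm (b)} All closed hyperbolic $4$-manifolds admitting a face-to-face
decomposition into compact right-angled polytopes are arithmetic and
commensurable.
\end{cor}

Theorem~\ref{t8} has no analogue in any smaller dimension.

\begin{theorem}
\label{t7}
For $4\le n\le 7$, there are infinitely many commensurability classes of
non-arithmetic right-angled polytopes of finite volume in $\H^n$.
\end{theorem}

From~\cite{Kol} we take the following observation: the facet of $P$ farthest
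from a given interior point has all its own facets close to one point. There it
is used to find a single small face of $P$. We apply it to the farthest face at
which the desired tiling breaks down. This face may be arbitrarily complicated,
but the parts of it responsible for the failure are close to one point, and
this leads to a contradiction. No computer calculations are used.

In Section~\ref{prelim} we collect the necessary facts on right-angled
polytopes. Sections~\ref{compact} and~\ref{lattices} are devoted to two
statements on $3$-dimensional polytopes, from which Theorems~\ref{t4}
and~\ref{t8} are derived in Section~\ref{res}. Theorem~\ref{t7} is proved in
Section~\ref{small}.

\section{Normals, heights and tilings}
\label{prelim}

We realize $\H^n$ as one sheet of the hyperboloid $(x,x)=-1$ in $\R^{n,1}$. All
polytopes are convex and have finite volume. The {\it normal} of a facet is its
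outward unit normal vector $e$, so that $P$ is given by the inequalities
$(x,e)\le 0$. A vertex may be finite or ideal. Two facets are {\it adjacent} if
they share a face of codimension $2$ meeting $\H^n$.

A right-angled polytope $P\subset\H^n$ has the following standard properties
(see~\cite{V85},~\cite{PV}).

\begin{itemize}
\item[{\sc (i)}]
The normals of distinct facets satisfy $(e,e')=0$ if the facets are adjacent,
and $(e,e')\le -1$ otherwise.

\item[{\sc (ii)}]
The faces of codimension $k$, other than ideal vertices, correspond to the sets
of $k$ pairwise orthogonal normals $e_1,\dots,e_k$. A face of dimension at least
$2$ is itself right-angled. Its normals are the normals of $P$ orthogonal to
$e_1,\dots,e_k$.

\item[{\sc (iii)}]
If $(e,e')=-1$, the facets are called {\it parallel}, and $e+e'$ represents an
ideal vertex of $P$. Every ideal vertex belongs to exactly $n-1$ pairs
$e_i,e_i'$ of parallel facets and to no other facets. Its link is a rectangular
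box, whose side lengths are in the same ratios as the collinear vectors
$e_i+e_i'$.
\end{itemize}

Fix an interior point $o$ of $P$. The {\it height} of a facet with normal $e$
is $h(e)=-(o,e)>0$. It is the hyperbolic sine of the distance from $o$ to the
hyperplane of the facet. The next lemma is the projection formula used
in~\cite{Kol}.

\begin{lemma}
\label{proj}
Let $G$ be the face defined by $e_1,\dots,e_k$, $k<n$, and put
$N(G)=1+\sum h(e_i)^2$. The orthogonal projection of $o$ to the plane of $G$ is
an interior point of $G$. With respect to this point, a normal $e$ of $G$ has
height $h(e)/\sqrt{N(G)}$.
\end{lemma}

\begin{proof}
The projection is $(o+\sum h(e_i)e_i)/\sqrt{N(G)}$. By {\sc (i)}, its product
with any normal $e\ne e_1,\dots,e_k$ is negative. If $e$ is orthogonal to all
$e_i$, this product equals $-h(e)/\sqrt{N(G)}$.
\end{proof}

\begin{lemma}
\label{angles}
Let $q$ be an interior point of a right-angled polygon. Choose $k\ge 2$ of its
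sides, numbered cyclically, with normals $e_i$ and heights $s_i$. Put
$t_i=s_i/\sqrt{1+s_i^2}$ and $c_i=-(e_i,e_{i+1})$. The perpendiculars from $q$
to these sides divide the full angle into angles $\delta_1,\dots,\delta_k$
satisfying
\begin{equation}
\label{cos}
\cos\delta_i=t_it_{i+1}-c_i\sqrt{(1-t_i^2)(1-t_{i+1}^2)}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{proj} the feet of the perpendiculars lie inside the sides, so the
perpendiculars have the same cyclic order as the sides. If $u_i$ is the unit
tangent vector of the $i$-th perpendicular at $q$, then
$e_i=s_iq+\sqrt{1+s_i^2}\,u_i$. Computing $(e_i,e_{i+1})$ gives~(\ref{cos}).
\end{proof}

Since $c_i\ge 0$, the right-hand side of~(\ref{cos}) increases with $t_i$ and
$t_{i+1}$. Hence upper bounds for heights give lower bounds for angles.

\subsubsection*{Notation}

$\bullet$ Heights inside a face are always taken with respect to the projection
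of the base point.

$\bullet$ A {\it tiling by} $D$ is the tiling generated by a congruent copy of
$D$. Its {\it walls} are the hyperplanes spanned by the facets of the tiles.
Two distinct walls are orthogonal or disjoint. A polytope is tiled by $D$ if and
only if all its facets lie in walls of one tiling by $D$.

$\bullet$ We put $\varphi=(1+\sqrt5)/2$ and define $\ell>0$ by
$\cosh\ell=\varphi$. Then $\sinh\ell=\coth\ell=\sqrt\varphi$. The regular
right-angled pentagon, dodecahedron and $120$-cell are denoted by $D_2$, $D_3$
and $D_4$. All their edges have length $\ell$.

$\bullet$ We write vectors of $\R^{8,1}$ as $(x;t)$, the quadratic form being
$|x|^2-t^2$. The normals of $P^8$ are $e_\alpha=(\alpha;1)$, where $\alpha$ runs
over the $240$ roots of the lattice $E_8$, $|\alpha|^2=2$. In the Klein model
$P^8$ is the Voronoi cell of $E_8$, which has circumradius $1$.

\section{Absence of non-integral edges}
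\label{compact}

We call an edge {\it integral} if its length is an integer multiple of $\ell$,
and {\it bad} otherwise. A face of dimension at least $2$ is {\it bad} if it
contains a bad edge.

\begin{lemma}
\label{vertex}
Let $v$ be a vertex of a compact right-angled polytope in $\H^k$, $2\le k\le4$.
There is a unique tiling $\T_v$ by $D_k$ whose walls contain the $k$ facets
through $v$. An edge $vw$ is integral if and only if $\T_v=\T_w$.
\end{lemma}

\begin{proof}
As $D_k$ is regular, exactly one copy of it has the same corner at $v$ as the
polytope. This copy determines $\T_v$. The line $vw$ is a union of edges of
tiles, so the walls of $\T_v$ orthogonal to it cross it exactly at the points
whose distance from $v$ is a multiple of $\ell$. The remaining $k-1$ facets
through $w$ contain $v$, and the second claim follows.
\end{proof}

\begin{lemma}
\label{walls}
Let $L\ne L'$ be walls of a tiling by $D_2$ at distance less than $2\ell$. Then
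either $L\perp L'$, or their common perpendicular is a side of a tile and so
has length $\ell$. In both cases $L$ and $L'$ determine the tiling.
\end{lemma}

\begin{proof}
Let $L$ and $L'$ be any two disjoint walls. Choose tiles $C$ and $C'$ with
sides on $L$ and $L'$ respectively, separated by as few walls as possible.
Suppose that a wall $M$ separates $C$ from $C'$. Reflecting either tile in $M$
decreases the number of separating walls, so $M$ is neither equal nor
orthogonal to $L$ or $L'$. Thus $M$ is disjoint from $L$ and $L'$ and separates
them.

Therefore, two disjoint walls either contain sides of one pentagon, and then
are joined by a side of it, or are separated by a third wall. By induction on
the number of separating walls, their distance is always at least $\ell$, and
in the second case it is at least $2\ell$. This proves the first claim. In both
cases of the lemma we know two orthogonal walls, and they determine the tiling.
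\end{proof}

For the rest of the section, $Q\subset\H^3$ is a compact right-angled polytope
with an interior base point such that
\begin{equation}
\label{near}
\mbox{\it every bad face of $Q$ has height less than $1$.}
\end{equation}
Nothing is assumed about the other faces. We will show that $Q$ has no bad
edges. Observe that if two planes in $\H^3$, or two lines in $\H^2$, have
heights less than $1$, then their distance $d$ is less than
$2\,{\rm arcsinh}\,1$, that is,
\begin{equation}
\label{three}
\cosh d<3 .
\end{equation}
Since $\cosh2\ell=2+\sqrt5$, this implies $d<2\ell$.

Let $f$ be a bad face, $E_1,\dots,E_k$ its bad edges in cyclic order, and $L_i$
the line containing $E_i$. The second face containing $E_i$ is also bad, so by
Lemma~\ref{proj} the height $s_i$ of $E_i$ in $f$ is less than $1$. We call the
part of $\partial f$ between $E_i$ and $E_{i+1}$ a {\it gap}. It is a single
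vertex or a path of integral edges. By Lemma~\ref{vertex}, all its vertices
define the same tiling $\T_i$ of the plane of $f$, and $L_i$, $L_{i+1}$ are
walls of $\T_i$. Since $E_i$ is bad, $\T_{i-1}\ne\T_i$. In particular, $k\ne1$.

By~(\ref{three}), Lemma~\ref{walls} applies to $L_i$ and $L_{i+1}$. These lines
determine $\T_i$, so $k\ne2$. Moreover, there are only two kinds of gaps.
Either $L_i\perp L_{i+1}$ and the gap is a vertex (a {\it short} gap), or
$L_i$ and $L_{i+1}$ are at distance $\ell$ (a {\it long} gap). We say that $f$
has {\it type} $(i,j)$ if it has $i$ short and $j$ long gaps. Lemma~\ref{angles}
assigns an angle $\delta$ to each gap, with $c=0$ for a short gap and
$c=\varphi$ for a long one.

\begin{lemma}
\label{types}
Every bad face has type $(5,0)$, $(3,1)$, $(4,1)$, $(2,2)$ or $(0,3)$. In the
last three cases one of its bad edges has height $s$ with $s^2>0.745$.
\end{lemma}

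\begin{proof}
In~(\ref{cos}) we have $t^2<1/2$ for all bad edges. Hence $\delta>60^\circ$ for
a short gap. For a long gap $\cos\delta<(1-\varphi)/2$, so $\delta>108^\circ$.
Thus $60i+108j<360$ and $i+j\ge3$. Besides the listed types, this allows
$(3,0)$, $(4,0)$, $(2,1)$ and $(1,2)$.

The first two do not occur, as a compact right-angled polygon has at least five
sides. In type $(2,1)$ one bad edge is the common perpendicular of the lines of
the other two, so it has length $\ell$, which is impossible. In type $(1,2)$,
let $L_1$ and $L_2$ meet at a vertex $v$. The normal $e_3$ of $E_3$ is determined
by the conditions $(e_3,e_1)=(e_3,e_2)=-\varphi$ and $(e_3,v)\le0$. The same
conditions hold for the side opposite to $v$ in the copy of $D_2$ placed in the
corner $v$. So $L_2$ and $L_3$ are walls of $\T_1$. Lemma~\ref{walls} gives
$\T_1=\T_2$, a contradiction.

Finally, suppose that $s^2\le0.745$ for all bad edges. Then a long gap has
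$\cos\delta\le(0.745-\varphi)/1.745<-1/2$, so $\delta>120^\circ$. This gives
$i+2j<6$.
\end{proof}

\begin{lemma}
\label{pent}
Every bad face has type $(5,0)$ or $(3,1)$.
\end{lemma}

\begin{proof}
Suppose that a bad face $f$ has one of the other three types, and let
$E=f\cap g$ be the edge provided by Lemma~\ref{types}. Put $a=h(f)^2$ and
$b=h(g)^2$. By Lemma~\ref{proj} and~(\ref{near}),
$$0.745\,(1+a)<b<1,$$
so $a<0.343$. We now work in the face $g$. Its bad edges have
$s^2<1/(1+b)<0.745$, so $g$ has type $(5,0)$ or $(3,1)$. The parameter $t$ of
any bad edge of $g$, and the parameter $t_E$ of the edge $E$, satisfy
$$
t^2<\frac1{2+b}<\frac{1}{2+0.745\,(1+a)},\qquad
t_E^2=\frac{a}{1+a+b}<\frac{a}{1.745\,(1+a)} .
$$
For three ranges of $a$, Table~\ref{tab} lists the resulting upper bounds $\tau$
for $t^2$ and $\tau_E$ for $t_E^2$, together with numbers
$$
\theta_1\le\arccos\sqrt{\tau\tau_E},\qquad
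\theta_2\le\arccos\tau,\qquad
\theta_3\le\arccos\bigl(\tau-\varphi(1-\tau)\bigr).
$$
By~(\ref{cos}), a short gap next to $E$ has angle greater than $\theta_1$, any
short gap has angle greater than $\theta_2$, and any long gap has angle greater
than $\theta_3$. A long gap next to $E$ has
$\cos\delta<0.23-\varphi\sqrt{0.635\cdot0.853}<-0.95$, so its angle exceeds
$160^\circ$.

\begin{table}[!h]
\begin{center}
\caption{Bounds for the angles in the face $g$.}
\label{tab}
\vspace{6pt}
\begin{tabular}{|c|cc|ccc|c|}
\hline
$a$&$\tau$&$\tau_E$&$\theta_1$&$\theta_2$&$\theta_3$&
$2\theta_1+\theta_2+\theta_3$\\
\hline
$[0,\,0.15]$&$0.365$&$0.075$&$80.4^\circ$&$68.5^\circ$&$131.4^\circ$&$360.7^\circ$\\
$[0.15,\,0.25]$&$0.351$&$0.115$&$78.4^\circ$&$69.4^\circ$&$134.3^\circ$&$360.5^\circ$\\
$[0.25,\,0.343]$&$0.342$&$0.147$&$77.0^\circ$&$70.0^\circ$&$136.2^\circ$&$360.2^\circ$\\
\hline
\end{tabular}
\end{center}
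\end{table}

If $g$ has type $(5,0)$, the sum of the angles exceeds $2\theta_1+3\theta_2$. If
$g$ has type $(3,1)$, the sum exceeds $\theta_1+2\theta_2+160^\circ$ when the
long gap is next to $E$, and $2\theta_1+\theta_2+\theta_3$ when it is not. In
each row all three numbers are greater than $360^\circ$, which is impossible.
\end{proof}

A face of type $(5,0)$ is a pentagon with five bad edges. In a face $f$ of type
$(3,1)$ the bad edges form a path $E_1,E_2,E_3,E_4$. We call $E_1$ and $E_4$ the
{\it end edges} of $f$, and the two endpoints of the path their {\it outer
vertices}. The other vertex of an end edge is its {\it inner vertex}. Denote by
$m(f)$ the common perpendicular of $L_1$ and $L_4$. It has length $\ell$.

A vertex of $Q$ is a {\it leaf} if it belongs to exactly one bad edge. For a bad
edge $E$ of length $|E|$, let $x(E)$ be the largest number congruent to $|E|$
modulo $\ell$ and satisfying $\cosh x(E)<3$.

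\begin{lemma}
\label{cut}
Let $f$ be a face of type $(3,1)$.

{\rm (a)} The segment $m(f)$ meets each end edge $E$ at distance $x(E)$ from its
inner vertex, and $\coth x(E_1)\coth x(E_4)=\varphi$.

{\rm (b)} If one of the outer vertices is not a leaf, then $f$ is a pentagon and
$m(f)$ is its only integral edge.
\end{lemma}

\begin{proof}
(a) The foot of $m(f)$ on $L_1$ is proportional to $e_4+\varphi e_1$. This
vector has non-positive product with every normal of $f$, and negative product
with $e_2$. So the foot lies on $E_1$ at some distance $x_1>0$ from the inner
vertex. Define $x_4$ in the same way. Then $m(f)$ cuts from $f$ a right-angled
pentagon (possibly $f$ itself) with consecutive sides
$x_1,|E_2|,|E_3|,x_4,\ell$. The pentagon formulas~\cite[Section~2.3]{Bus} give
$$\cosh\ell=\coth x_1\coth x_4,\qquad \cosh|E_3|=\sinh\ell\,\sinh x_1 .$$
As $|E_3|$ is the distance between $L_2$ and $L_4$,
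inequality~(\ref{three}) yields $1/\sqrt\varphi<\sinh x_1<3/\sqrt\varphi$. Hence
$$\cosh x_1<3<1+\varphi^{3/2}<\cosh(x_1+\ell).$$
By Lemma~\ref{walls}, the foot of $m(f)$ is a vertex of the tiling of the long
gap. So is the outer vertex of $E_1$, and therefore $|E_1|-x_1$ is a multiple of
$\ell$. Thus $x_1=x(E_1)$, and likewise $x_4=x(E_4)$.

(b) Suppose that the outer vertex of $E_1$ is not a leaf. Then both vertices of
$E_1$ belong to other bad edges, so the two faces of $Q$ orthogonal to $E_1$ at
its vertices are bad. By~(\ref{three}), $\cosh|E_1|<3$. Since $x(E_1)\le|E_1|$
by (a), we get $x(E_1)=|E_1|$. So $m(f)$ lies on a side of $f$, and $f$ coincides
with the pentagon above.
\end{proof}

\begin{lemma}
\label{leaves}
$Q$ has no leaves.
\end{lemma}

\begin{proof}
Suppose that $w$ is a leaf, lying on a bad edge $E$. Each of the two faces
containing $E$ has an integral edge at $w$. So it has type $(3,1)$, with $E$ as
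an end edge and $w$ as its outer vertex. Let $f$ be one of these faces, and let
$w'$ be its other outer vertex.

We claim that $w'$ is a leaf. Otherwise, by Lemma~\ref{cut}(b), $ww'$ is an
integral edge $f\cap g$. The other edge of $g$ at $w'$ is bad, so $g$ has type
$(3,1)$ and $w'$ is one of its outer vertices. By Lemma~\ref{cut}(b) again, $g$
has only one integral edge. But both edges of $g$ at the leaf $w$ are integral.
This proves the claim.

Passing across end edges, we obtain a closed chain of faces $f_1,\dots,f_r$ of
type $(3,1)$, in which $f_i$ and $f_{i+1}$ have a common end edge $E^{(i)}$ with
the same outer vertex. By Lemma~\ref{cut}(a), the segments $m(f_i)$ and
$m(f_{i+1})$ meet $E^{(i)}$ at the same point. Let $M_i$ be the plane orthogonal
to $E^{(i)}$ at this point. Both $M_i$ and $M_{i+1}$ contain $m(f_{i+1})$ and
are orthogonal to $f_{i+1}$, so all $M_i$ coincide with one plane $M$. The
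segments $m(f_i)=M\cap f_i$ are then the sides of the convex polygon $M\cap Q$.
This polygon has right angles and sides of length $\ell$, so it is $D_2$, and
$r=5$.

The numbers $y_i=\coth x(E^{(i)})$ satisfy $y_iy_{i+1}=\varphi$ for all $i$
modulo $5$. Since $5$ is odd, $y_i=\sqrt\varphi$, that is, $x(E^{(i)})=\ell$.
Hence $E^{(i)}$ is integral, a contradiction.
\end{proof}

\begin{lemma}
\label{local4}
Under assumption~{\rm(\ref{near})}, all edges of $Q$ are integral.
\end{lemma}

\begin{proof}
By Lemmas~\ref{pent}, \ref{cut}(b) and~\ref{leaves}, a bad face is a pentagon
with at most one integral edge. Each of its vertices lies on a bad edge, and
hence on at least two. So all three faces at such a vertex are bad.
Consequently, if $Q$ has a bad edge, then all faces of $Q$ are bad pentagons,
and $Q$ is combinatorially a dodecahedron. A compact right-angled polytope in
$\H^3$ is determined by its combinatorial type~\cite{And}, so $Q$ is congruent
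to $D_3$. But $D_3$ has no bad edges.
\end{proof}

\section{Unimodular lattices and 3-dimensional faces}
\label{lattices}

In the non-compact case edges may be infinite, and we use lattices instead of
lengths. A {\it unimodular lattice} in $\R^{n,1}$ is a lattice of full rank
with integer scalar products and determinant $-1$. The following fact is well
known.

\begin{lemma}
\label{p8}
Let $\Lambda\subset\R^{8,1}$ be a unimodular lattice. The hyperplanes $u^\perp$,
where $u\in\Lambda$ and $(u,u)=1$, are the walls of a tiling by $P^8$.
\end{lemma}

\begin{proof}
All such lattices are isometric~\cite[Chapter~V]{Ser}, so we may take
$\Lambda=\{(x;t):x\in E_8,\ t\in\Z\}$. The hyperplanes $u^\perp$ are the mirrors
of a discrete reflection group preserving $\Lambda$. None of them contains the
point $(0;1)$, and the nearest ones to this point are the $e_\alpha^\perp$. So
the $e_\alpha$ are normals of the chamber containing $(0;1)$. Any further
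normal $(x;t)$ of this chamber would satisfy $(x,\alpha)\le t$ for all roots
$\alpha$. This implies $|x|\le t$, which is impossible for a unit vector.
\end{proof}

For the rest of the section, $G\subset\H^3$ is a right-angled polytope with an
interior base point. We denote a face and its normal by the same letter. We
assume that the faces of $G$ are divided into {\it old} and {\it new} ones so
that the following holds.

\begin{itemize}
\item[(A)] Every new face $e$ has $h(e)^2<1/5$.
\item[(B)] Every old face $f$ is equipped with a unimodular lattice
$\Lambda(f)\subset\R^{3,1}$ containing $f$ and all faces adjacent to $f$.
Adjacent old faces have the same lattice.
\end{itemize}

Let $\Sigma$ be the Coxeter diagram of the new faces. Its nodes are the new
faces, and two nodes are joined if they are not orthogonal.

\begin{lemma}
\label{diagram}
Any two new faces satisfy $(e,e')>-7/5$. The diagram $\Sigma$ has no cycles of
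length $3$ or $4$, and each node is joined with at most two others.
\end{lemma}

\begin{proof}
Let $p$ be the base point. If $w$ is a sum of $k$ new faces, then
$(w,w)\ge-(w,p)^2>-k^2/5$. For $k=2$ this gives the first claim. The sum of the
nodes of a $k$-cycle has $(w,w)\le k-2k$, which is impossible for $k=3,4$.

Suppose that $d$ is joined with $e_1,e_2,e_3$. These three faces are pairwise
orthogonal, so they meet at a finite vertex $v$. Put $h_i=h(e_i)$ and
$c_i=-(d,e_i)\in[1,7/5)$. Then $p=\rho v-\sum h_ie_i$ and
$d=\sigma v-\sum c_ie_i$, where $\rho,\sigma\ge0$ and
$$\rho^2=1+\sum h_i^2,\qquad 2\le\sigma^2=\sum c_i^2-1<5 .$$
By the Cauchy--Schwarz inequality, $\rho\ge(\sqrt5+\sum h_i)/\sqrt8$ and
$\sum c_i\le\sqrt{3(\sigma^2+1)}\le3\sigma/\sqrt2$. Using $c_i>\sigma/\sqrt8$ and
$h_i<1/\sqrt5$, we obtain
$$
h(d)=\rho\sigma-\sum c_ih_i
\ge\frac{\sqrt5\,\sigma}{\sqrt8}-\sum\Bigl(c_i-\frac{\sigma}{\sqrt8}\Bigr)h_i
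>\frac{\sqrt8\,\sigma-\sum c_i}{\sqrt5}
\ge\frac{\sigma}{\sqrt{10}}\ge\frac1{\sqrt5},
$$
contrary to (A).
\end{proof}

We say that new faces $a,d,b$ form a {\it basic triple} if $(a,b)=0$ and
$(a,d)=(b,d)=-1$. Their Gram matrix has determinant $-1$, so they span an
orthogonal direct summand of any integral lattice containing them. Hence a
basic triple lies in exactly one unimodular lattice. This lattice is spanned
by $a,d,b$ and a unit vector $m$ orthogonal to them.

\begin{lemma}
\label{triple}
The unimodular lattice containing a basic triple contains all new faces.
\end{lemma}

\begin{proof}
Let $a,d,b$ be the triple, and let $z=a+d$ and $z'=b+d$ be the corresponding
ideal vertices of $d$. By Lemma~\ref{diagram}, any other new face is orthogonal
to $d$ and to at least one of $a,b$. Since $(z,b)=(z',a)=(z,z')=-1$, it has the
form
$$\pm m+\lambda z\quad\mbox{or}\quad\pm m+\lambda z',\qquad
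\lambda\in\{0\}\cup[1,7/5).$$
It remains to exclude $\lambda>1$. By symmetry, suppose that $x=m+\lambda z$ is a
new face with $1<\lambda<7/5$.

There is no new face $y=\pm m+\mu z'$ with $1\le\mu<7/5$. Indeed, the product
$(x,y)=\pm1-\lambda\mu$ would lie in $(-1,0)$ or be less than $-2$, contrary to
{\sc (i)} or to Lemma~\ref{diagram}. Thus every new face adjacent to $d$
contains $z$.

The edge $d\cap x$ joins $z$ with a vertex $u$, and $u\ne z'$ because
$(x,z')\ne0$. Continue along $\partial d$ from $u$ to $z'$, and let
$d\cap f_1,\dots,d\cap f_r$ be the edges passed. They do not contain $z$, so the
faces $f_1,\dots,f_r$ are old. Put $f_0=x$, and for $0\le i<r$ consider the vertex
of $d$ between $f_i$ and $f_{i+1}$. If it is finite, then $f_i$ and $f_{i+1}$ are
adjacent. If it is ideal, then both are adjacent to the face parallel to $d$
at this vertex. That face is old, since the only new faces parallel to $d$ are
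$a$ and $b$, and they touch $d$ at $z$ and $z'$.

By (B), the lattices $\Lambda(f_1),\dots,\Lambda(f_r)$ coincide and contain $x$.
They also contain $b$, which is adjacent to $f_r$. Hence $\lambda=-(x,b)$ is an
integer, a contradiction.
\end{proof}

\begin{lemma}
\label{local8}
There is a unimodular lattice which contains all faces of $G$ and equals
$\Lambda(f)$ for every old face $f$.
\end{lemma}

\begin{proof}
Suppose first that all faces are new. Apply Lemma~\ref{angles} to all sides of
one face, having $i$ finite and $j$ ideal vertices. Here $t^2<1/6$. A finite
vertex gives $\cos\delta<1/6$, so $\delta>80^\circ$. An ideal vertex gives
$\cos\delta<-2/3$, so $\delta>131^\circ$. Since the face has positive area,
$i+2j\ge5$. The only possibility is $i=1$, $j=2$. Then the three adjacent faces
form a basic triple, and Lemma~\ref{triple} applies.

Now suppose that old faces exist. By a {\it region} we mean a connected
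component of the set of old faces with respect to adjacency. For a region $R$,
let $B(R)$ be the set of new faces adjacent to a face of $R$. All faces of $R$
have the same lattice $\Lambda(R)$, and it contains $R\cup B(R)$. If every
$B(R)$ contains a basic triple, then by Lemma~\ref{triple} every $\Lambda(R)$
contains all new faces. So these lattices share a basic triple and coincide,
and we are done.

Assume that some $B(R)$ contains no basic triple. The product of two distinct
faces of $B(R)$ is an integer greater than $-7/5$, so it is $0$ or $-1$. As
$\Sigma$ has no $3$-cycles, each face of $B(R)$ is orthogonal to all the others
except at most one. It follows that the faces of $B(R)$ have a common vertex
$v$. Indeed, if two of them are parallel, all the others pass through their
common ideal vertex. Otherwise they are pairwise orthogonal, and {\sc (ii)}
applies.

In any convex $3$-polytope, the set $U$ of faces not containing a given vertex
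$v$ is connected with respect to adjacency, and every other face is adjacent
to a face of $U$. In our case $U$ is disjoint from $B(R)$, so a face of $U$
adjacent to a face of $R$ belongs to $R$. Hence $R$ meets $U$, and therefore
contains $U$. Then every face of $G$ lies in $R\cup B(R)$, and $\Lambda(R)$ is the
required lattice.
\end{proof}

\section{Right-angled polytopes of maximal dimension}
\label{res}

\begin{proof}[\bf Proof of Theorem~\ref{t4}]
Let $P\subset\H^4$ be a compact right-angled polytope with an interior base
point. Suppose that $P$ has a bad edge, and let $Q$ be a bad facet of maximal
height. A bad $2$-face of $Q$ has the form $Q\cap F$, where the facet $F$ is bad
as well. By Lemma~\ref{proj}, its height in $Q$ is
$$\frac{h(F)}{\sqrt{1+h(Q)^2}}\le\frac{h(Q)}{\sqrt{1+h(Q)^2}}<1 .$$
So $Q$ satisfies~(\ref{near}) and has no bad edges by Lemma~\ref{local4}. This
contradicts the choice of $Q$.

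Thus all edges of $P$ are integral. By Lemma~\ref{vertex}, the tilings $\T_v$
coincide for all vertices $v$ of $P$, and every facet of $P$ lies in a wall of
this tiling.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t8}]
Let $P\subset\H^8$ be a right-angled polytope. Choose the base point so that
the heights of the facets are pairwise distinct. Order the $3$-faces $G$ of $P$
so that the numbers $N(G)$ from Lemma~\ref{proj} do not increase. A $2$-face
lies in six facets. We call the intersection of the five highest of them its
{\it parent}. The parent is the first $3$-face containing the given $2$-face.

We go through the $3$-faces in order, and on reaching $G$ we assign a unimodular
lattice $\Lambda(f)\subset\R^{8,1}$ to each $2$-face $f$ with parent $G$. We
maintain two properties for the $2$-faces treated so far:
\begin{itemize}
\item[(1)] $\Lambda(f)$ contains the normals of all facets of $P$ which contain
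an edge of $f$;
\item[(2)] $\Lambda(f)=\Lambda(f')$ if $f$ and $f'$ have a common edge.
\end{itemize}

Let $G$ be the current $3$-face, defined by $e_1,\dots,e_5$. Call a $2$-face of
$G$ new if its parent is $G$, and old otherwise. The normal $e$ of a new face
is lower than each $e_i$, so $h(e)^2/N(G)<1/5$. This is condition (A). Each old
face already has a lattice. By (1), it is the orthogonal sum of
$\Z e_1\oplus\dots\oplus\Z e_5$ and a unimodular lattice in the linear span of
$G$. By (1) and (2), these summands satisfy (B). Lemma~\ref{local8} now gives a
unimodular lattice $\Lambda\subset\R^{8,1}$ which contains $e_1,\dots,e_5$ and
all normals of $G$, and equals $\Lambda(f)$ for all old faces $f$. We assign
$\Lambda$ to all new faces.

Property (1) is clearly preserved. To check (2), let a new face $f$ share an
edge $E$ with a $2$-face $f'$ of $P$ treated earlier. Then $E$ lies in a
$3$-face preceding $G$. If both faces of $G$ containing $E$ were new, then
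$e_1,\dots,e_5$ would be the five highest of the seven facets containing $E$,
and $G$ would be the first $3$-face containing $E$. So $E$ lies in an old face
$f''$ of $G$, and $\Lambda(f')=\Lambda(f'')=\Lambda=\Lambda(f)$.

At the end every $2$-face has a lattice. Any two $2$-faces of a convex polytope
are connected by a chain of $2$-faces in which consecutive members share an
edge, so all these lattices coincide. By (1), the common lattice contains all
normals of $P$. It remains to apply Lemma~\ref{p8}.
\end{proof}

\begin{proof}[\bf Proof of the corollary]
(a) Let $P$ be tiled by $D$, where $D=D_4$ or $P^8$. Then $\Gamma(P)$ is a
subgroup of finite index in $\Gamma(D)$. The group $\Gamma(D)$ is arithmetic,
since it has finite index in the arithmetic simplex group $[5,3,3,4]$ or in
${\rm O}(8,1;\Z)$ respectively (see~\cite{V67}). The claim on the volume is clear.

Fix a tile in $P$ and draw the rays from its center orthogonal to its facets.
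As $D$ is centrally symmetric, each ray runs through centers of tiles and
crosses their facets orthogonally. So it leaves $P$ orthogonally to a facet.
Different rays give different facets, because the perpendicular from a point to
a hyperplane is unique.

(b) Lift the decomposition to $\H^4$. Two polytopes sharing a facet are bounded
by the same four hyperplanes at any vertex of this facet. By Theorem~\ref{t4}
and Lemma~\ref{vertex}, all polytopes of the decomposition therefore define
the same tiling by $D_4$. The fundamental group of the manifold preserves this
tiling, so it has finite index in its symmetry group $[5,3,3,4]$.
\end{proof}

\section{Absence of rigidity in smaller dimensions}
\label{small}

We glue together two different polytopes having congruent facets. This is the
usual source of non-arithmetic and of incommensurable Coxeter polytopes,
see~\cite{V15},~\cite{BDR} and also~\cite{GMZZ}. Our first piece is a facet $P^7$
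of $P^8$. The second is a section of $P^8$ by a hyperplane of symmetry
(compare with the use of faces of Coxeter polytopes in~\cite{All}).

The Weyl group of $E_8$ is transitive on pairs of roots with scalar product
$1$, so all $6$-faces of $P^8$ are congruent to one polytope $P^6$. We measure
heights from the point $(0;1)$. All facets of $P^8$ have height $1$. By
{\sc (iii)}, the links of the ideal vertices of $P^8$, and hence of $P^7$, are
cubes.

\begin{lemma}
\label{section}
Let $\gamma$ be a root of $E_8$. The section $S=P^8\cap(\gamma;0)^\perp$ is a
right-angled $7$-polytope. It has an ideal vertex whose link is a box with
sides $1,1,1,1,1,\sqrt2$. The two facets at the ends of the long side are
congruent to $P^6$.
\end{lemma}

\begin{proof}
In the Klein model $S$ is a convex polytope contained in the closed ball, so it
has finite volume. Project the normals of $P^8$ to $(\gamma;0)^\perp$. The roots
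$\pm\gamma$ impose no condition on $S$. The other roots give the unit vectors
$$
e_\beta\quad\mbox{for }(\beta,\gamma)=0,\qquad\qquad
m_\alpha=\frac{e_\alpha+e_{\alpha-\gamma}}{\sqrt2}\quad\mbox{for }
(\alpha,\gamma)=1 .
$$
We have $(m_\alpha,e_\beta)=\sqrt2\,(e_\alpha,e_\beta)$ and
$(m_\alpha,m_{\alpha'})=2(e_\alpha,e_{\alpha'})-1$. So the product of any two
distinct vectors in the list is $0$ or at most $-1$, and $S$ is right-angled.
The facet with normal $m_\alpha$ is the $6$-face of $P^8$ defined by $e_\alpha$
and $e_{\alpha-\gamma}$.

Choose roots $\alpha,\alpha'$ with
$(\alpha,\gamma)=(\alpha',\gamma)=(\alpha,\alpha')=1$. Then $m_\alpha$ and
$m_{\alpha'}$ are parallel. The other facets through their common ideal vertex
are orthogonal to $m_\alpha$, so they are of the form $e_\beta$. Since
$h(e_\beta)=1$ and $h(m_\alpha)=h(m_{\alpha'})=\sqrt2$, the shape of the link
follows from {\sc (iii)}.
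\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t7}]
Gluing two right-angled polytopes along congruent facets produces a
right-angled polytope. Let $z$ be the ideal vertex from Lemma~\ref{section}.
Glue a copy of $P^7$ to $S$ along the facet $m_\alpha$. The long side of the link
of $z$ grows by $1$. The facet now lying at this end of the long side is
parallel to $m_\alpha$, so it is unaffected by the gluing and is congruent to
$P^6$. After $k$ such gluings the long side equals $k+\sqrt2$. Intersecting
$7-n$ pairwise adjacent facets through $z$ that contain the long direction, we
obtain a right-angled $n$-polytope $R_k$ in which the link of $z$ has sides
$1,\dots,1,k+\sqrt2$.

The translations in $\Gamma(R_k)$ fixing $z$ form a Euclidean lattice. Up to a
factor, its quadratic form is
$$q_k=x_1^2+\dots+x_{n-2}^2+\omega_ky^2,\qquad \omega_k=k^2+2+2k\sqrt2 .$$
A non-cocompact arithmetic reflection group is defined by a rational quadratic
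form~\cite{V67}, so the forms of its translation lattices are proportional to
rational ones. As $\omega_k$ is irrational, $R_k$ is not arithmetic.

Suppose that $q_k$ and $cq_l$, where $c>0$ and $k,l\ge2$, differ by a rational
change of variables. For any $\Q$-linear map $\psi\colon\R\to\Q$, the rational
forms obtained by applying $\psi$ to their coefficients have equal ranks. Since
$n-2\ge2$, this means that $\psi(1)=0$ if and only if $\psi(c)=0$, and
$\psi(\omega_k)=0$ if and only if $\psi(c\,\omega_l)=0$. Hence $c$ and
$\omega_k/\omega_l$ are rational. This gives $k+2/k=l+2/l$, so $k=l$.

Commensurable groups have the same parabolic fixed points and commensurable
translation lattices at these points, and each of them has finitely many cusps.
So one commensurability class gives only finitely many forms up to a factor and
a rational change of variables. It therefore contains only finitely many of
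the polytopes $R_k$.
\end{proof}

\end{document}
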